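\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{cor}{Corollary}
\newtheorem*{question}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\abs}[1]{\left|#1\right|}

\title{Subcritical Contact Manifolds Have Finite Hofer Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that Shelukhin's Hofer norm is bounded on the universal cover of the contactomorphism group of every subcritically fillable contact manifold of dimension at least three, including $S^1\times S^2$. We also show that Legendrian regular homotopies can be deformed to have arbitrarily small energy, which answers a question of Cant, and that every connected non-compact contact manifold is orderable.
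\end{abstract}
\maketitle

\section{Introduction}

Let $(Y^{2n+1},\xi)$, $n\ge1$, be a contact manifold with contact form $\alpha$. A contact isotopy $\varphi_t$ with generating vector field $X_t$ is determined by its \emph{contact Hamiltonian} $H_t=\alpha(X_t)$. For closed $Y$, the \emph{contact Hofer norm} of \cite{She} is defined on the universal cover $\widetilde{\mathrm{Cont}}_0(Y)$ by
\[
\abs{\varphi}=\inf\int_0^1\max_Y\abs{H_t}\,\dd t,
\]
where the infimum runs over the isotopies representing $\varphi$. It is symmetric and subadditive, and different contact forms give equivalent norms.

Similarly, a path of Legendrian immersions $i_t$ of a closed manifold has a Hamiltonian $h_t=\alpha(\partial_ti_t)$ and a \emph{length} $\int_0^1\max\abs{h_t}\dd t$. Its \emph{oscillation energy} $\int_0^1(\max h_t-\min h_t)\dd t$ is at most twice its length. Minimizing length among paths of embeddings gives the Shelukhin--Chekanov--Hofer pseudo-metric of \cite{RZ}.

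Cant \cite{Can} and Nakamura \cite{NakV} used a rescaling argument of Sikorav (see \cite{Che}) to show that this pseudo-metric can vanish when $Y$ is non-compact. Each of the three results below also comes from a rescaling. The main one concerns closed manifolds.

\subsection{The diameter of the contactomorphism group}

\begin{theorem}\label{thm:diam}
Let $W$ be a connected Weinstein manifold of finite type and dimension $2n\ge2$, and let $Y$ be the ideal contact boundary of $W\times\C$. For every contact form on $Y$, the contact Hofer norm is bounded on $\widetilde{\mathrm{Cont}}_0(Y)$.
\end{theorem}

By Cieliebak's splitting theorem (see \cite{CE}), these are exactly the boundaries of subcritical Weinstein domains of dimension at least four. In dimension three they are $S^3$ and the connected sums of copies of $S^1\times S^2$, with their tight contact structures. The isotopy extension theorem gives:

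\begin{cor}
For such a $Y$ there is a constant $D=D(\alpha)$ so that any two isotopic closed Legendrians are joined by an isotopy of length at most $D$.
\end{cor}

\subsubsection{Relation to earlier work}
A closed contact manifold is \emph{orderable} if it has no contractible loop of contactomorphisms with positive Hamiltonian \cite{EP}. In that case the time $t$ Reeb flow has norm $\abs t$ by \cite{HedL}, so the diameter is infinite. The manifolds in Theorem \ref{thm:diam} are known to be non-orderable. This is due to Eliashberg--Kim--Polterovich \cite{EKP} when $W$ is itself subcritical, and to Hedicke--Shelukhin \cite{HS} in general. The latter paper relates non-orderability to the possibility of shortening the Reeb flow. Theorem \ref{thm:diam} shortens \emph{every} contact isotopy to a uniform length.

We borrow two ingredients from \cite{HS} and from the work of Courte--Massot \cite{CM} on conjugation invariant norms: isotopies supported away from the skeleton of a page are bounded, and subcritical skeleta can be avoided by general position. These suffice when $W$ has no handles of index $n$. We also use that contact submanifolds move at almost no cost, in the spirit of \cite{RZ,DRS}.

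The new step concerns the Legendrian cells of the skeleton, which general position cannot remove. A single isotopy of $S^1\times S^2$, lifted to covers of large degree, pushes these cells arbitrarily close to a contact submanifold, and its length stays bounded as the degree grows.

The argument uses the product structure, and it falls short of the general problem:

\begin{question}
Is the contact Hofer norm bounded for every closed non-orderable contact manifold?
\end{question}

\subsection{Regular homotopies}

Minimizing length among paths of Legendrian \emph{immersions} defines a pseudo-metric $\mathrm{dist}_{\mathcal I,\alpha}$. It is shown in \cite{Can} that on each isotopy class of embeddings it is either zero or non-degenerate, and Question 3 of that paper asks if the second case occurs. It does not.

\begin{theorem}\label{thm:imm}
Let $(Y,\alpha)$ be any contact manifold of dimension at least three, and let $i_t$ be a regular homotopy of Legendrian immersions of a closed manifold. Then $i_t$ is homotopic, with fixed endpoints, to regular homotopies of arbitrarily small length. In particular, $\mathrm{dist}_{\mathcal I,\alpha}$ vanishes on every regular homotopy class.
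\end{theorem}

The closest earlier results are Laudenbach's positive loops of immersions \cite{Lau}, the three-dimensional example in \cite{Can}, and the small energy isotopies of loose Legendrians in \cite{NakS,dPN}. As in the last two papers, the saving comes from fronts with many sheets. Our construction is an explicit formula, valid in all dimensions, and needs no $h$-principle.

\subsection{Non-negative loops}

One might expect the non-compact manifolds on which the pseudo-metric degenerates to be non-orderable. The next result rules this out. Call an isotopy \emph{non-negative} if $H_t\ge0$.

\begin{theorem}\label{thm:order}
Let $\varphi_t$ be a non-negative loop of contactomorphisms, based at the identity, of a connected contact manifold. Suppose that every $\varphi_t$ fixes a point $y_0$, and that the Maslov index of the loop $\dd\varphi_t|_{\xi_{y_0}}$ is not positive. Then $\varphi_t=\id$ for all $t$.
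\end{theorem}

\begin{cor}
A connected non-compact contact manifold has no non-constant, non-negative, compactly supported loop of contactomorphisms. Thus the relation of \cite{EP} is a partial order on its group of compactly supported contactomorphisms.
\end{cor}

Orderability of $\R^{2n+1}$ and $\R^{2n}\times S^1$ was proved with generating functions in \cite{Bhu,San}. Those proofs also produce monotone numerical invariants, and ours does not. On the other hand, the corollary applies to overtwisted manifolds. For instance, the non-orderable overtwisted sphere of \cite{HedO} becomes orderable when one point is removed.

\section{Proofs of Theorems}

Sections \ref{sec:diam}, \ref{sec:imm} and \ref{sec:order} treat the three theorems in order and are independent of each other. Hamiltonian vector fields satisfy $\omega(X_H,\cdot)=-\dd H$.

\subsection{Proof of Theorem \ref{thm:diam}}\label{sec:diam}

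For an open set $U\subset Y$, let $b(U)\in[0,\infty]$ be the supremum of $\abs\varphi$ over the classes of isotopies compactly supported in $U$. We must show $b(Y)<\infty$.

\subsubsection{Two general lemmas}

\begin{lemma}\label{lem:split}
Let $A,A'\subset Y$ be compact, and suppose $\varphi_t(A)\cap A'=\emptyset$ for all $t$. Then $\varphi_t=\varphi'_t\varphi''_t$, where $\varphi'_t$ is supported in $Y\setminus A'$ and $\varphi''_t$ is supported in $Y\setminus A$.
\end{lemma}

\begin{proof}
Multiply the Hamiltonian by a function equal to $1$ near $\bigcup_t\varphi_t(A)$ and to $0$ near $A'$. The resulting isotopy $\varphi_t'$ agrees with $\varphi_t$ near $A$.
\end{proof}

\begin{lemma}\label{lem:sub}
Let $B\subset Y$ be a closed contact submanifold, and let $\varphi_t$ be a contact isotopy which is the identity on an open neighborhood $V$ of a compact set $E$. There are contact isotopies $\chi_t$ with arbitrarily small Hamiltonian, equal to the identity near $E$, such that $\chi_t(B)=\varphi_t(B)$ for all $t$.
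\end{lemma}

\begin{proof}
Put $B_t=\varphi_t(B)$, and let $\nu_t$ be the $\dd\alpha$-orthogonal of $TB_t\cap\xi$ in $\xi$. Then $TY|_{B_t}=TB_t\oplus\nu_t$. Let $u_t$ be the $\nu_t$-component of the generator $X_t$ of $\varphi_t$. Choose functions $G_t$ with
\[
G_t|_{B_t}=0,\qquad \dd G_t|_{\nu_t}=-\dd\alpha(u_t,\cdot)|_{\nu_t}.
\]
Both $\dd G_t$ and $\dd\alpha(u_t,\cdot)$ vanish on $TB_t\cap\xi$, so the contact vector field of $G_t$ equals $u_t$ along $B_t$. It differs from $X_t$ by a vector tangent to $B_t$, and hence its flow carries $B$ to $B_t$.

Only the $1$-jet of $G_t$ along $B_t$ has been used. Cutting off in a thin neighborhood of $B_t$ makes $G_t$ as small as we like. The $1$-jet is zero along $B_t\cap V$, so a second cut-off makes $G_t$ vanish near $E$.
\end{proof}

\subsubsection{The complement of a skeleton}\label{sec:model}

Let $(W,\lambda)$ be any Liouville manifold of finite type, with core $W_c$. Let $r:W\to[0,\infty)$ be the radial coordinate of the symplectization $W\setminus W_c$, extended by zero. Give $\C$ the coordinate $z=x+iy=\abs ze^{i\theta}$ and the form $\lambda_\C=\frac12(x\,\dd y-y\,\dd x)$. Then $Y$ is the quotient of $(W\times\C)\setminus(W_c\times0)$ by the Liouville flow, for which $r$ and $\abs z^2$ are homogeneous of degree one. Contact isotopies of $Y$ correspond to Hamiltonians of degree one. Introduce the disjoint compact subsets
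\[
B=\{z=0\},\qquad \Lambda_\pm=\{r=0,\ y=0,\ \pm x>0\}
\]
of $Y$. The set $B$ is a contact submanifold, and $\Lambda_\pm$ are copies of $W_c$.

Fix a smooth convex function $F$ with $F(u)=1$ for $u\le1$, $F'(u)>0$ for $u>1$, and $F(u)=u/2$ for $u\ge3$. Define $\rho>0$ by $\rho^2=\abs z^2F(r/\abs z^2)$, which equals $r/2$ near $z=0$. We use the contact form $\alpha=(\lambda+\lambda_\C)/\rho^2$. The contact Hamiltonian associated to a function $H$ of degree one is then $H/\rho^2$.

Let $g_t$ be the flow of $H=-y\rho$. It preserves $r$, and
\begin{equation}\label{eq:flow}
\dot x=\rho+y\,\partial_y\rho,\qquad \dot y=-y\,\partial_x\rho,\qquad \dot\rho=\rho\,\partial_x\rho .
\end{equation}

\begin{lemma}[compare \cite{HS}]\label{lem:skeleton}
Every compact subset of $Y\setminus\Lambda_-$ is carried into $\{x>0\}$ by $g_t$ for large $t$. Moreover, $b(Y\setminus\Lambda_+)=b(Y\setminus\Lambda_-)<\infty$.
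\end{lemma}

\begin{proof}
Consider the functions $f=x/\rho\in[-1,1]$ and $a=(x\partial_x\rho+y\partial_y\rho)/\rho\in[0,1]$ on $Y$. Note that $a=1$ exactly where $\rho=\abs z$, and that $a=0$ near $B$. By \eqref{eq:flow},
\[
\dot f=1-a\cos2\theta .
\]
This is positive unless $f=\pm1$, in which case $\dot\rho=\pm\rho$. An orbit which remains in $\{f=-1\}$ has $\rho\to0$. Since $\rho^2\ge r/2$, it lies in $\Lambda_-$. Every other orbit enters the forward invariant open set $\{f>0\}$, and the first claim follows.

Let $K=\{f\ge0\}$. After a bounded time, forward orbits from $K$ satisfy $\dot\rho\ge\rho/2$, and backward orbits from $\partial K$ satisfy $\dot\rho\le-\rho/2$. We have $g_t^*\alpha=(\rho/\rho\circ g_t)^2\alpha$, and $H$ is conserved. Hence there is a constant $C$ such that:
\begin{itemize}
\item for $t\ge0$, the conformal factor of $g_t$ on $K$ and the function $\abs H/\rho^2$ on $g_t(K)$ are less than $Ce^{-t}$;
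\item for $t\le0$, the function $\abs H/\rho^2$ on $g_t(\partial K)$ is less than $Ce^{t}$.
\end{itemize}

Let $\varphi_s$ be supported in $Y\setminus\Lambda_-$, and thus in $g_{-T}(K)$ for some $T$. Let $c$ be the isotopy over the time interval $[-T,T']$ obtained by cutting off $H$ to a small neighborhood of $g_t(\partial K)$ for $t\le0$, and of $g_t(K)$ for $t\ge0$. Then $\abs c\le2C$. The first part of $c$ carries $g_{-T}(K)$ to $K$, and the second agrees with $g_{T'}$ on $K$. Therefore the Hamiltonian of $c\varphi_sc^{-1}$ tends uniformly to zero as $T'\to\infty$, and $\abs\varphi\le4C$.

Finally, the strict contactomorphism $z\mapsto-z$ exchanges $\Lambda_+$ and $\Lambda_-$.
\end{proof}

\subsubsection{A periodic isotopy}

For $W=T^*S^1$, with $S^1=\R/\Z$ and $\lambda=p\,\dd q$, the manifold $Y$ is the tight $S^1\times S^2$. We use one fact about it, from \cite{CDL}: \emph{two oriented Legendrian knots, smoothly isotopic to $S^1\times\mathrm{pt}$, are Legendrian isotopic if their rotation numbers agree.}

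The knots $\Lambda_+$ and $\{z=0,\,p>0\}$ both belong to this smooth class. Approximate the second by a Legendrian knot, and add small stabilizations until its rotation number is that of $\Lambda_+$. We obtain a Hamiltonian $K_t(q,p,z)$ of degree one whose time one map takes $\Lambda_+$ into $\{p>0\}$.

The next lemma takes place in the quotient of $(T^*\R^n\times\C)\setminus\{p=z=0\}$ by the Liouville flow, where again $\Lambda_+=\{p=0,y=0,x>0\}$. We write $\|q\|=\max_j\abs{q_j}$.

\begin{lemma}\label{lem:local}
There are constants $C,d,\delta>0$ and an angle $\theta_0$, at distance at least $\delta$ from $0$, with the following property. For each positive integer $N$ there is a Hamiltonian $K^N_t$ of degree one, supported in $\{\|q\|<N+1\}$, such that $\abs{K_t^N}\le C(\abs p+\abs z^2)$ and such that every point of the time one image of $\Lambda_+$ satisfies one of these conditions:
\begin{enumerate}
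\item[(a)] $\abs p\ge\delta\abs z^2$;
\item[(b)] $\|q\|\ge N-2d$, and $\theta$ has distance at least $\delta$ from $\theta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=(p_1,p')$. Let $\beta$ be a bump function equal to $1$ near $0$, and put
\[
\widetilde K_t=\beta\!\left(\frac{\abs{p'}^2}{p_1^2+\abs z^4}\right)K_t(q_1,p_1,z).
\]
This is smooth and $\Z^n$-periodic in $q$. Its flow preserves $\{p'=0\}$ and acts there as the flow of $K_t$. Thus it takes $\Lambda_+$ into $\{\abs p\ge\delta\abs z^2\}$ for small $\delta$.

Let $\beta_N$ equal $1$ on $[-N,N]$ and have support in $(-N-1,N+1)$, its two ends being translates of fixed profiles. Set $K^N_t=\beta_N(q_1)\cdots\beta_N(q_n)\widetilde K_t$. Periodicity and homogeneity give the constant $C$, and also a bound $\|\dot q\|\le d$ independent of $N$. A point of $\Lambda_+$ with $\|q\|<N-d$ follows the flow of $\widetilde K_t$, so its image satisfies (a). The other points have images with $\|q\|\ge N-2d$.

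Cut $\Lambda_+$ into closed unit lattice cubes. The image of a cube depends only on the Hamiltonian over its $(d+1)$-neighborhood. Up to lattice translation there are therefore only finitely many images, as the cube and $N$ vary. Each is a compact Legendrian, so $p\,\dd q+\frac12\abs z^2\dd\theta$ vanishes on it, and its points with $p=0$ are critical points of $\theta$. By Sard's theorem some $\theta_0\ne0$ is not the value of $\theta$ at any such point. By compactness, after decreasing $\delta$, no image has a point with $\abs p<\delta\abs z^2$ and with $\theta$ within $\delta$ of $\theta_0$.
\end{proof}

\subsubsection{Moving the skeleton towards the binding}

Now let $(W,\lambda_W)$ be Weinstein. After a Weinstein homotopy \cite{CE}, the critical points of index $n$ lie on a single level above all the others. Their cocores $C_1,\dots,C_m$ are then disjoint, properly embedded Lagrangian planes. The stable manifolds of the other critical points have dimension less than $n$ and form a compact set $\Sigma_0$. The backward Liouville flow takes each compact subset of $W\setminus\bigcup C_j$ into any given neighborhood of $\Sigma_0$.

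Apply the Legendrian neighborhood theorem at infinity and the relative Lagrangian neighborhood theorem on the compact part of $C_j$. After rescaling $(q,p)\mapsto(sq,p/s)$, this gives disjoint proper symplectic embeddings
\[
T^*[-2,2]^n\hookrightarrow W
\]
whose fibers over $0$ are the $C_j$, and for which $\lambda_W-p\,\dd q=\dd f_j$ with $f_j=0$ for large $\abs p$. Cutting off $f_j$ in $q$, we obtain a compactly supported function $f_W$ such that $\lambda=\lambda_W-\dd f_W$ equals $p\,\dd q$ near each $T^*[-1,1]^n$.

From now on $Y,B,\Lambda_\pm,r,\rho$ refer to $\lambda$. A large level set of $\rho$ is transverse to the Liouville fields of all the forms $\lambda+t\,\dd f_W+\lambda_\C$, $t\in[0,1]$. By Gray's theorem, $Y$ is contactomorphic to the manifold defined by $\lambda_W$. Applying Lemma \ref{lem:skeleton} to $\lambda_W$ as well, we obtain a compact set $\Theta\subset Y$, a finite union of submanifolds of dimension at most $n$, with
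\[
b(Y\setminus\Theta)<\infty .
\]

\begin{prop}\label{prop:main}
There are compact sets $E,\Sigma\subset Y\setminus\Lambda_-$ and a constant $C_1$ such that:
\begin{enumerate}
\item[(i)] $\Sigma$ is a finite union of submanifolds of dimension less than $n$;
\item[(ii)] $E$ can be moved into any neighborhood of $\Sigma$ by a contact isotopy supported in $Y\setminus\Lambda_-$;
\item[(iii)] $\Lambda_+$ can be moved into any neighborhood of $B\cup E$ by some $\sigma$ with $\abs\sigma\le C_1$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $W'$ be the complement in $W$ of the $m$ copies of $T^*(-\frac12,\frac12)^n$. It is closed and invariant under the Liouville flow of $\lambda$. With $\delta$ from Lemma \ref{lem:local}, let $S$ be the sector $\{z\ne0,\ \abs{\theta-\pi}<\delta\}$, and put
\[
E=\{[w,z]\in Y: w\in W',\ z\notin S\}.
\]

We begin with (i) and (ii). Equations \eqref{eq:flow} involve only $(r,x,y)$. So there is a time $T$, depending only on $\delta$ and $F$, with $g_T(E)\subset\{x>0\}$. During this time $w$ moves with velocity $-y\,\partial_r\rho\;X_r$. The coefficient has degree zero, is bounded in terms of $F$, and vanishes near $r=0$.

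We are free to take $r=\epsilon r_0$, with $r_0$ fixed and $\epsilon$ small. Then $w$ either stays fixed, or its projection to $\{r_0=1\}$ follows the Reeb flow for a time $O(\epsilon)$. The intersections of $W'$ and $\bigcup C_j$ with $\{r_0=1\}$ are disjoint and compact. We may therefore fix $\epsilon$ so that
\[
g_T(E)\subset\{[w,z]:x>0,\ w\notin\textstyle\bigcup C_j\}.
\]

Normalizing $x=\sqrt2$ identifies $\{x>0\}$ with $W\times\R$, with contact form $\lambda_W+\dd s$, where $s=y/\sqrt2-f_W$. Let $\Sigma=\Sigma_0\times\{s=0\}$. The backward Liouville flow of $\lambda_W$, combined with $s\mapsto e^{-t}s$, is a contact flow which takes $g_T(E)$ into any neighborhood of $\Sigma$. The whole motion of $E$ avoids $\Lambda_-$, so it can be cut off near $\Lambda_-$.

For (iii), put $k=N+1$. On each $T^*[-1,1]^n\times\C$ use the Hamiltonian
\[
K^N_t(kq,\,p/k,\,z),
\]
and extend it by zero. Its absolute value is at most $C(\abs p/k+\abs z^2)\le C'\rho^2$, where $C'$ \emph{does not depend on $N$}. Follow its flow by the rotation of $\C$ taking $\theta_0$ to $\pi$, and call the result $\sigma_N$. Then $\abs{\sigma_N}$ is bounded by a constant $C_1$.

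The part of $\Lambda_+$ outside the cubes is only rotated, and lands in $E$. Points in case (b) of Lemma \ref{lem:local} land in $E$ once $(N-2d)/k\ge\frac12$. Points in case (a) land in $\{\abs p\ge\delta k\abs z^2\}$, and so approach $B$ uniformly as $N\to\infty$.
\end{proof}

\subsubsection{Decomposing an arbitrary isotopy}

Let $\varphi_t$ be a contact isotopy of $Y$, and put $b_0=b(Y\setminus\Lambda_\pm)$.

The trace $\bigcup_t\varphi_t(\Sigma)$ and the set $\Theta$ are finite unions of smooth images of manifolds of dimension at most $n$, while $\dim Y=2n+1$. Finitely many contact vector fields span $TY$. By Sard's theorem there is a contactomorphism $\gamma$, close enough to the identity that its conformal factor is at most $2$, for which $\gamma(\Theta)$ misses the trace. Lemma \ref{lem:split} gives
\[
\varphi_t=\varphi'_t\psi_t,\qquad \abs{\varphi'}\le2\,b(Y\setminus\Theta),
\]
where $\psi_t$ is the identity on a neighborhood $V$ of $\Sigma$.

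By Proposition \ref{prop:main}(ii), choose $c$ supported in $Y\setminus\Lambda_-$ with $c(E)\subset V$. Then $\abs c\le b_0$. Apply Lemma \ref{lem:sub} to $\psi_t$, $c(B)$ and $c(E)$. This gives
\[
\psi_t=\chi_t\eta_t,\qquad\abs\chi\le1,
\]
where $\eta_t$ preserves the compact set $c(B\cup E)$. That set misses $\Lambda_-$, so it has a neighborhood $U$ with $\eta_t(U)\cap\Lambda_-=\emptyset$ for all $t$.

By Proposition \ref{prop:main}(iii), choose $\sigma$ with $\abs\sigma\le C_1$ and $c\sigma(\Lambda_+)\subset U$. Lemma \ref{lem:split} now gives $\eta_t=\eta'_t\eta''_t$, where $\eta'_t$ is supported in $Y\setminus\Lambda_-$ and $(c\sigma)^{-1}\eta''_t(c\sigma)$ is supported in $Y\setminus\Lambda_+$. Hence
\[
\abs{\eta'}\le b_0,\qquad\abs{\eta''}\le b_0+2(b_0+C_1).
\]
All these factorizations are identities between isotopies, so they hold in the universal cover. We conclude that
\[
\abs\varphi\le 2\,b(Y\setminus\Theta)+1+4b_0+2C_1 .
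\]
The right side does not depend on $\varphi$. This proves Theorem \ref{thm:diam}.\qed

\subsection{Proof of Theorem \ref{thm:imm}}\label{sec:imm}

Call a regular homotopy \emph{short} if the conclusion of the theorem holds for it. Concatenations and reversals of short paths are short, and paths of reparametrizations have length zero. Corners in time can be smoothed without changing the length.

\subsubsection{Reduction to a coordinate cube}

Let $\Lambda$ be the domain. By compactness of $[0,1]$, it is enough to show that for each $t_0$ the part of the path between $t_0$ and any sufficiently close $t_1$ is short.

Extend $i_{t_0}$ to a strict contact immersion of a fiberwise convex neighborhood $U$ of the zero section in $(J^1\Lambda,\dd z-p\,\dd q)$. For $t$ near $t_0$, the immersion $i_t$ is, up to reparametrization, the $1$-jet of a small function $f_t$. Using a partition of unity, deform this path of functions to a piecewise linear path, each segment of which adds a function supported in a small cube. For $t_1$ close to $t_0$ all of this takes place in $U$.

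Adding a $1$-jet is a strict contactomorphism. So it suffices to treat the path $j^1(tf)$, where $f$ is supported in $(-1,1)^n$ inside a chart $(-5,5)^n$, working in an arbitrary neighborhood of the trace of this path.

\subsubsection{A family of folded immersions}

Write points of the chart as $(s,y)\in\R\times\R^{n-1}$. Fix cut-off functions $\beta(y)$ and $\gamma(y)$, with $\beta=1$ near $[-1,1]^{n-1}$ and $\gamma=1$ near the support of $\beta$. Fix $\ell(s)$, supported in $(-4,4)$, with $\ell(s)=s$ on $[-3,3]$. Fix $e(s)$, supported in $(3,4)$, with integral $1$.

Let $w:\R\to\R$ be smooth, equal to the identity for $\abs s\ge3$, and map $[-3,3]$ to itself. Define
\begin{align*}
Q&=(Q_1,y),& Q_1&=(1-\beta(y))s+\beta(y)w(s),\\
P_1&=\gamma(y)\Bigl(\ell(s)-e(s)\int_\R\ell\,\partial_sQ_1\,\dd s\Bigr),& Z&=\int_{-\infty}^sP_1\,\partial_sQ_1\,\dd s,
\end{align*}
and $P=(P_1,\ \partial_yZ-P_1\partial_yQ_1)$. Then $P$ and $Z$ are compactly supported, and $\dd Z=P\,\dd Q$. Wherever $\dd Q$ has a kernel, that kernel is spanned by $\partial_s$ and $\partial_sP_1=1$. Thus $(Q,\kappa P,\kappa Z)$ is a Legendrian immersion if $\kappa>0$, or if $w'>0$ everywhere.

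Call a triple $(w,c,\kappa)$, with $c:\R\to[0,1]$ smooth and $\kappa\ge0$, \emph{admissible} if:
\begin{enumerate}
\item[(i)] $c$ is constant near each point of $w^{-1}([-1,1])$;
\item[(ii)] $\kappa>0$, or $w'>0$ everywhere.
\end{enumerate}
To such a triple associate the map
\[
(q,p,z)=\bigl(Q,\ \ c(s)\,(\dd f)\circ Q+\kappa P,\ \ c(s)\,f\circ Q+\kappa Z\bigr).
\]
Near each point, either $c$ is constant or $f$ vanishes near the value of $Q$. So the map is locally obtained from $(Q,\kappa P,\kappa Z)$ by adding a $1$-jet, and it is a Legendrian immersion. It agrees with the zero section outside a compact part of the chart. Along a path of admissible triples its Hamiltonian is
\begin{equation}\label{eq:ham}
h=\dot c\,(f\circ Q)+\dot\kappa Z+\kappa(\dot Z-P\dot Q).
\end{equation}
Observe that changing $w$ costs only $O(\kappa)$.

\subsubsection{The staircase}

Fix $m$ and points $-3<s_0<\dots<s_{2m+1}<3$. Choose $w_0$ with $w_0(s_j)=-2$ for even $j$ and $w_0(s_j)=2$ for odd $j$. Choose $w_\pm$ with positive derivative and
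\[
w_-(s_0)=w_+(s_{2m})=-2,\qquad w_-(s_1)=w_+(s_{2m+1})=2 .
\]
Take disjoint closed intervals $I_j$ around $s_j$, $1\le j\le2m$, so small that $w_-,w_0>1$ on the odd ones and $w_0,w_+<-1$ on the even ones.

Let $c_-$ increase from $0$ to $1$, rising by $1/m$ inside each odd interval and locally constant elsewhere. Define $c_+$ in the same way with the even intervals. Then
\begin{equation}\label{eq:stairs}
c_-=0\text{ on }w_-^{-1}([-1,1]),\qquad c_+=1\text{ on }w_+^{-1}([-1,1]),\qquad \abs{c_+-c_-}\le1/m .
\end{equation}
For $\kappa>0$, join the following triples by straight segments:
\begin{multline*}
(\id,0,0)\to(w_-,0,0)\to(w_-,c_-,\kappa)\to(w_0,c_-,\kappa)\\
\to(w_0,c_+,\kappa)\to(w_+,c_+,\kappa)\to(w_+,1,0)\to(\id,1,0).
\end{multline*}
Every triple on this path is admissible, so we obtain a regular homotopy from the zero section to $j^1f$. By \eqref{eq:stairs}, the first term of \eqref{eq:ham} vanishes except on the middle segment, and the total length is at most
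\[
\frac{\max\abs f}{m}+C_m\kappa .
\]
Taking $m$ large and then $\kappa$ small makes this as small as desired.

It remains to identify the homotopy class. Deform $c_t$ linearly to the constant function $t$, then $w_t$ linearly to the identity, and then $\kappa_t$ to zero. Each deformation preserves admissibility and the endpoints, and the result is $j^1(tf)$. For small $\kappa$, all the immersions involved lie close to $\bigcup_tj^1(tf)$. This proves Theorem \ref{thm:imm}.\qed

\subsection{Proof of Theorem \ref{thm:order}}\label{sec:order}

\subsubsection{The linearized loop}

Take Darboux coordinates $(u,z)\in\C^n\times\R$ at $y_0$, with the standard rotationally symmetric form, and let $H_t\ge0$ be the Hamiltonian for this form. The origin is fixed, so $H_t(0)=0$. It is a minimum, so $\dd H_t(0)=0$. The Hessian $S_t\ge0$ of $H_t$ in the $u$ directions generates the symplectic loop $A_t=\dd\varphi_t|_{\xi_{y_0}}$.

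The Maslov index $\mu$ is half the degree of $t\mapsto\det^2(A_tL)$, for any Lagrangian subspace $L$. Differentiating the argument of this function gives
\[
2\pi\mu=\int_0^1\operatorname{tr}\bigl(S_t|_{A_tL}\bigr)\,\dd t .
\]
Since $\mu\le0$, the non-negative form $S_t$ vanishes on every Lagrangian subspace. Hence $S_t=0$.

\subsubsection{Unique continuation}

Conjugate $\varphi_t$ by the dilation $(u,z)\mapsto(\epsilon u,\epsilon^2z)$. The resulting loop $\varphi^\epsilon_t$ has Hamiltonian
\[
H^\epsilon_t=\epsilon^{-2}H_t(\epsilon u,\epsilon^2z)\ge0 .
\]
By the previous step, $H_t^\epsilon\to0$ with all derivatives on compact sets as $\epsilon\to0$. Thus $\varphi_t^\epsilon\to\id$ in the same sense.

Fix a closed Legendrian through the origin. Its Heisenberg translates form a compact family of Legendrians $\Lambda_a\ni a$, indexed by the points $a$ of the closed unit ball. For small $\epsilon$, and all $a$ and $t$, the Legendrian $\varphi^\epsilon_t(\Lambda_a)$ is the $1$-jet of a function $f_t$ in a standard neighborhood of $\Lambda_a$. We have
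\[
\partial_tf_t=H^\epsilon_t\circ j^1f_t\ge0,\qquad f_0=f_1=0 .
\]
So $f_t=0$, and $H_t^\epsilon$ vanishes on $\Lambda_a$. It follows that $H_t^\epsilon$ vanishes on the unit ball, and $\varphi_t$ is the identity near $y_0$ for all $t$.

Finally, consider the set of points $y$ with $\varphi_t(y)=y$ and $\dd\varphi_t(y)=\id$ for all $t$. It is closed and non-empty. Each of its points satisfies the hypothesis on $y_0$, so it is also open. By connectedness it is the whole manifold. This proves Theorem \ref{thm:order}, and the corollary follows by taking $y_0$ outside the support.\qed

\begin{thebibliography}{EKP06}

\bibitem[Bhu01]{Bhu} M.~Bhupal, \emph{A partial order on the group of contactomorphisms of $\R^{2n+1}$ via generating functions}, Turkish J. Math. 25 (2001).

\bibitem[Can23]{Can} D.~Cant, \emph{Remarks on the oscillation energy of Legendrian isotopies}, arXiv:2301.06205.

\bibitem[CDL15]{CDL} F.~Chen, F.~Ding and Y.~Li, \emph{Legendrian torus knots in $S^1\times S^2$}, J. Knot Theory Ramifications 24 (2015).

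\bibitem[CE12]{CE} K.~Cieliebak and Y.~Eliashberg, \emph{From Stein to Weinstein and back}, AMS Colloquium Publications 59, 2012.

\bibitem[Che00]{Che} Yu.~Chekanov, \emph{Invariant Finsler metrics on the space of Lagrangian embeddings}, Math. Z. 234 (2000).

\bibitem[CM18]{CM} S.~Courte and P.~Massot, \emph{Contactomorphism groups and Legendrian flexibility}, preprint, 2018.

\bibitem[dPN26]{dPN} \'A.~del Pino and L.~Nakamura, \emph{The size of an overtwisted disk}, arXiv:2610.35755.

\bibitem[DRS22]{DRS} G.~Dimitroglou Rizell and M.~Sullivan, \emph{$C^0$-limits of Legendrians and positive loops}, arXiv:2212.09190.

\bibitem[EKP06]{EKP} Y.~Eliashberg, S.~S.~Kim and L.~Polterovich, \emph{Geometry of contact transformations and domains: orderability versus squeezing}, Geom. Topol. 10 (2006).

\bibitem[EP00]{EP} Y.~Eliashberg and L.~Polterovich, \emph{Partially ordered groups and geometry of contact transformations}, Geom. Funct. Anal. 10 (2000).

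\bibitem[Hed24]{HedL} J.~Hedicke, \emph{Lorentzian distance functions in contact geometry}, J. Topol. Anal. 16 (2024).

\bibitem[Hed26]{HedO} J.~Hedicke, \emph{A non-orderable overtwisted contact structure on the sphere}, arXiv:2608.12102.

\bibitem[HS24]{HS} J.~Hedicke and E.~Shelukhin, \emph{Non-orderability and the contact Hofer norm}, arXiv:2411.19887.

\bibitem[Lau08]{Lau} F.~Laudenbach, \emph{Positive Legendrian regular homotopies}, arXiv:0809.0802.

\bibitem[Nak21]{NakS} L.~Nakamura, \emph{Small energy isotopies of loose Legendrian submanifolds}, preprint, 2021.

\bibitem[Nak23]{NakV} L.~Nakamura, \emph{Legendrians with vanishing Shelukhin-Chekanov-Hofer metric}, arXiv:2301.07575.

\bibitem[RZ20]{RZ} D.~Rosen and J.~Zhang, \emph{Chekanov's dichotomy in contact topology}, Math. Res. Lett. 27 (2020).

\bibitem[San11]{San} S.~Sandon, \emph{Contact homology, capacity and non-squeezing in $\R^{2n}\times S^1$ via generating functions}, Ann. Inst. Fourier 61 (2011).

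\bibitem[She17]{She} E.~Shelukhin, \emph{The Hofer norm of a contactomorphism}, J. Symplectic Geom. 15 (2017).

\end{thebibliography}
\end{document}
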